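\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}

\title{Sum-avoiding subsets of superpolylogarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For a finite set $A$ of integers, call $S\subseteq A$ sum-avoiding if no two distinct elements of $S$ have their sum in $A$. We prove that every set of $N$ integers has a sum-avoiding subset of size $(\log N)^{\Omega(\log\log N)}$. This improves the bounds of the form $(\log N)^{1+c}$ obtained by Sanders and by Beker for the Erd\H{o}s--Moser problem, and it answers a question of Green.
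\end{abstract}

\section{Introduction}

Given a finite set $A\subseteq\Z$, a subset $S\subseteq A$ is \emph{sum-avoiding} if $x+y\notin A$ for all distinct $x,y\in S$. Equivalently, $S$ is independent in the graph on $A$ that joins two numbers when their sum belongs to $A$. Let $\phi(N)$ be the largest integer such that every set of $N$ integers has a sum-avoiding subset of size $\phi(N)$. The problem of estimating $\phi(N)$ was raised by Erd\H{o}s and Moser~\cite{Erdos} in 1965.

Klarner and Choi (see~\cite{Erdos,Choi}) showed that $\phi(N)=\Omega(\log N)$, and Ruzsa~\cite{Ruzsa} improved the constant. The first superlogarithmic bound is due to Sudakov, Szemer\'edi and Vu~\cite{SSV}. It was strengthened by Dousse~\cite{Dousse} and Shao~\cite{Shao}, and then by Sanders~\cite{SandersEM}, who proved that $\phi(N)\ge(\log N)^{1+c}$ for some $c>0$ and all large $N$. The best previous result we know of is that of Beker~\cite{Beker}, who used the Kelley--Meka method to show that any $c<1/68$ is admissible.

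All of these bounds are consistent with $\phi(N)$ being a small power of $\log N$. Green~\cite[Problem 2]{Green100} asked whether one can always find a sum-avoiding subset of size $(\log N)^{100}$. We show that the answer is yes, with any constant in place of $100$.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $N$,
\[
\phi(N)\ge(\log N)^{c\log\log N}.
\]
\end{thm}

In the other direction, Ruzsa gave a construction from lattice points in high-dimensional balls.

\begin{thm}[Ruzsa~\cite{Ruzsa}]\label{thm:ruzsa}
We have $\phi(N)\le e^{O(\sqrt{\log N})}$.
\end{thm}

In the language of Ramsey theory, let $N(m)$ be the least integer such that every finite set of at least $N(m)$ integers has a sum-avoiding subset of size $m$. The earlier upper bounds on $N(m)$ were of the form $2^{m^{\Theta(1)}}$. Theorems~\ref{thm:main} and~\ref{thm:ruzsa} give
\[
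m^{\Omega(\log m)}\le N(m)\le \exp\big(\exp(O(\sqrt{\log m}))\big)=2^{m^{o(1)}}.
\]
So $N(m)$ has intermediate growth, although we do not determine its order.

The heart of the proof is a statement about ordered colorings of groups. Let $G$ be an abelian group of odd order, and let $h:G\to\Z$ assign a \emph{height} to each element. Define the graph $\cG_h$ on $G$ by joining $x$ and $y$ when
\[
h(x)=h(y)<h\Big(\frac{x+y}{2}\Big).
\]

\begin{thm}\label{thm:height}
There is a constant $c>0$ such that, for every abelian group $G$ of sufficiently large odd order and every $h:G\to\Z$, the graph $\cG_h$ has an independent set of size at least $(\log|G|)^{c\log\log|G|}$.
\end{thm}

Theorem~\ref{thm:main} follows from a robust form of Theorem~\ref{thm:height}, in which the height of $x$ is roughly the largest $t$ with $2^tx\in A$.

Our induction is modeled on the one used by He, Nie, Post and Verstra\"ete~\cite{HNPV} to find $3$-graphs with quasipolynomial Ramsey numbers. They apply the statement from one stage inside many subsets and examine the cuts between these subsets. If all the cuts are sparse, they obtain an independent set. If some cut is dense, they pass to neighborhoods in that cut, where a bounded parameter has dropped, and this gives the statement for the next stage. We run this dichotomy with translates of Bohr sets as the subsets. Sparse cuts let us combine $M$ independent sets into one. Dense cuts trap much of the set $\{h\ge t\}$ in a few small, structured neighborhoods, which lowers a potential. We can afford $\Omega(\log M)$ stages with $M=(\log|G|)^{\Omega(1)}$.

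Several other ideas are borrowed. Assembling an independent set across sparse cuts goes back to Erd\H{o}s and Hajnal~\cite{EH}, and dilation by powers of two appears in~\cite{SSV,SandersEM}. Lemma~\ref{lem:cell} combines dependent random choice with the almost-periodicity method of Croot and Sisask~\cite{CS}, in the manner of Sanders~\cite{SandersBR}, Kelley and Meka~\cite{KM}, and Bloom and Sisask~\cite{BS}.

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:height}}

We first fix the parameters. Logarithms are natural unless a base is shown. Let $M$ be a sufficiently large integer, and set
\[
\ell=\lfloor\tfrac12\log M\rfloor,\qquad n=M^\ell,\qquad \eta=e^{-M}.
\]
For $0\le k\le\ell$, set
\[
L_k=n^{23\cdot4^k},\qquad J_k=M^5-(k+1)M^4.
\]
Since $4^\ell\le M^{0.7}$, we have $M\le n\le L_k\le e^{M^{3/4}}$. Thus any fixed power of $M$, $n$ or $L_k$ is smaller than $1/\eta$, which we use without further comment.

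In all the lemmas below, $G$ is an abelian group of odd order at least $e^{M^{21}}$ and $h:G\to\Z$ is fixed. Write $\alpha(S)$ for the independence number of $\cG_h[S]$, and let
\[
Y_t=\{x\in G:h(x)\ge t\}.
\]
Two adjacent elements of $Y_t$ have their midpoint in $Y_{t+1}\subseteq Y_t$. We write $\lambda\cdot X=\{\lambda x:x\in X\}$ and $\mu_C(X)=|X\cap C|/|C|$.

The Caro--Wei inequality (see~\cite{AS}) says that the independence number of a graph is at least $\sum_v1/(\deg v+1)$. In particular, a graph on $v\ge 2a$ vertices with independence number less than $a$ has at least $v^2/(2a)$ ordered pairs of adjacent vertices.

For a nonempty set $\Gamma$ of characters of $G$, the \emph{Bohr set} of rank $d=|\Gamma|$ and radius $\rho$ is
\[
B=\{x\in G:|\gamma(x)-1|\le\rho\text{ for all }\gamma\in\Gamma\}.
\]
Let $B_\delta$ be the Bohr set with the same characters and radius $\delta\rho$. We call $B$ \emph{regular} if $\big||B_{1+\delta}|-|B|\big|\le100d|\delta||B|$ whenever $|\delta|\le1/(100d)$. It is standard that $|B|\ge(\rho/2\pi)^d|G|$ for $\rho\le2$, and that $B_\delta$ is regular for some $\delta\in[1/2,1]$; see~\cite[Section 4.4]{TV} and~\cite{SS}.

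\begin{defn}
For $1\le j\le M^5$, a Bohr set has \emph{depth at most $j$} if it is regular, its rank is at most $jM^5$, and its radius lies in $[e^{-jM^5},2]$. A translate of such a set is a \emph{cell} of depth at most $j$. For Bohr sets $B$ and $B'$, write $B'\prec B$ if $B'\subseteq B$ and $|B+B'+B'|\le(1+\eta^3)|B|$.
\end{defn}

The group $G$ is a cell of depth at most $1$, and every cell has at least $\eta^{-4}$ elements. Since doubling is an automorphism of $G$, if $B$ has depth at most $j$ then so does $2\cdot B$. Note also that $B''\subseteq B'\prec B$ implies $B''\prec B$. We need three further facts.
\begin{itemize}
\item[(B1)] If $B$ has depth at most $j<M^5$, then some $B'\prec B$ has depth at most $j+1$. Indeed, take a regular $B_\delta$ with $\eta^4/2\le\delta\le\eta^4$.
\item[(B2)] If $B'\prec B$, the set $C$ is a translate of $B$, and $v\in B'+B'$, then every $f:G\to[0,1]$ satisfies $|\E_{x\in C}f(x+v)-\E_{x\in C}f(x)|\le\eta^3$. This holds because $|(C+v)\setminus C|\le\eta^3|C|$.
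\item[(B3)] If $B'\prec B$ and $X$ lies in a translate of $B$, then some translate of $B'$ contains at least $|X||B'|/(2|B|)$ elements of $X$. To see this, average over the at most $2|B|$ centers in $X+B'$.
\end{itemize}

We use the following almost-periodicity theorem. It is the case $\epsilon=1/4$, $\sigma=1$ of the cited result, applied after shrinking $B$ to a regular Bohr set, with the bounds weakened.

\begin{thm}[Schoen and Sisask {\cite[Theorem 5.4]{SS}}]\label{thm:ap}
There is an absolute constant $C_0$ with the following property. Let $B\subseteq G$ be a Bohr set of rank $d$ and radius $\rho\le 2$, let $Q\ge2$, and let $X_1,X_2,D\subseteq G$ be nonempty sets with $|X_1+B|\le Q|X_1|$ and $|X_2|\le|D|\le Q|X_2|$. Then there is a regular Bohr set $B^*\subseteq B$ of rank at most $d+C_0\log^4Q$ and radius at least $\rho(dQ)^{-C_0}$ such that, for every $v\in B^*$,
\[
\big|\PP[x_1+x_2+v\in D]-\PP[x_1+x_2\in D]\big|\le1/4,
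\]
where $x_1\in X_1$ and $x_2\in X_2$ are independent and uniform.
\end{thm}

Our first lemma takes a set with no large independent set and finds a cell in which it is dense. The cell can also be made to mostly avoid a prescribed set $R$.

\begin{lem}\label{lem:cell}
Let $W$ be a translate of a Bohr set $B$, and let $B'\prec B$ have depth at most $j\le M^5-3$. Let $Y=Y_t$, $R\subseteq G$ and $\beta\ge\eta$. Suppose that $Z\subseteq W\cap Y$ satisfies $\alpha(Z)<n$, $\mu_W(Z)\ge\beta/10$, and
\[
\mu_W(2\cdot Y-x)\le20\beta\qquad\text{for all }x\in Z.
\]
Then there are a Bohr set $B^*\subseteq B'$ of depth at most $j+3$ and a translate $C$ of $B^*$ such that
\[
\mu_C(Z)\ge n^{-3}\qquad\text{and}\qquad\mu_C(R)\le n^3\,\frac{\mu_W(R)+\eta}{\mu_W(Z)}.
\]
\end{lem}

\begin{proof}
Since $|Z|\ge2n$ and $\alpha(Z)<n$, at least $|Z|^2/(2n)$ pairs $(x,z)\in Z^2$ satisfy $x+z\in2\cdot Y$. Hence at least $|Z|/(4n)$ elements $x\in Z$ have at least $|Z|/(4n)$ such partners $z$. By (B3), some translate of $B'$ contains a set $X$ of these elements with $|X|\ge\eta|B'|/(80n)$.

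Let $F=(2\cdot Y)\cap(W+X)$. For any $x_0\in X$ we have $W+X\subseteq W+x_0+B'+B'$, so
\[
|F|\le(20\beta+\eta^3)|W|\le210|Z|.
\]
For $y\in F$, put $X^y=X\cap(y-Z)$. Then $\sum_{y\in F}|X^y|\ge|X||Z|/(4n)$, and the Cauchy--Schwarz inequality gives $\sum_{y\in F}|X^y|^2\ge|X|^2|Z|/(3360n^2)$.

Call $v\in G$ \emph{popular} if $|Z\cap(Z-v)|\ge4n^{-3}|Z|$, and let $b_y$ be the number of ordered pairs in $X^y$ whose difference is not popular. Any such pair lies in $X^y$ for fewer than $4n^{-3}|Z|$ values of $y$. Therefore
\[
\sum_{y\in F}\big(|X^y|^2-8b_y\big)\ge|X|^2|Z|\Big(\frac1{3360n^2}-\frac{32}{n^3}\Big)\ge\frac{|X|^2|Z|}{4000n^2}.
\]
So there is a set $X'=X^y$ with $|X'|\ge|X|/(1000n)\ge\eta^2|B'|$ in which at least $7/8$ of the ordered pairs have a popular difference.

For at least half of the elements $x\in X'$, the difference $x'-x$ is popular for at least $3/4$ of all $x'\in X'$. Choose $B'''\prec B''\prec B'$ with $B'''$ of depth at most $j+2$. By (B3), some translate of $B''$ contains a set $X_1$ of these elements $x$ with $|X_1|\ge\eta^2|B''|/4$. In particular,
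\[
|-X_1+B'''|\le2|B''|\le\eta^{-3}|X_1|.
\]
Let $D$ be the set of popular elements of $X'-X_1$, so that $|D|\le2|B'|\le\eta^{-3}|X'|$. By averaging, there is $X_2\subseteq X'$ of size $\min(|X'|,|D|)$ such that $\PP[x_2-x_1\in D]\ge3/4$ for independent uniform $x_1\in X_1$ and $x_2\in X_2$.

Apply Theorem~\ref{thm:ap} to $B'''$ and the sets $-X_1,X_2,D$, with $Q=\eta^{-3}$. The rank grows by $O(M^4)$ and the radius shrinks by a factor $e^{O(M)}$, so the resulting $B^*$ has depth at most $j+3$. For every $v\in B^*$ we have $\PP[x_2-x_1+v\in D]\ge1/2$. Hence, for some $a\in G$, at least half of the elements of $a+B^*$ are popular. It follows that
\[
\sum_{z\in Z}\mu_{z+a+B^*}(Z)=\E_{v\in a+B^*}|Z\cap(Z-v)|\ge2n^{-3}|Z|.
\]
Thus at least $n^{-3}|Z|$ elements $u\in G$ satisfy $\mu_{u+B^*}(Z)\ge n^{-3}$. Each of the cells $u+B^*$ meets $W$ and so lies in $W+B'+B'$. The sum of $\mu_{u+B^*}(R)$ over these $u$ is therefore at most
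\[
|R\cap(W+B'+B')|\le(\mu_W(R)+\eta)|W|.
\]
Take $C$ to be the cell with the smallest term in this sum.
\end{proof}

Next we bound how much the density of $Y_t$ can fall when $t$ increases by one.

\begin{lem}\label{lem:oneheight}
Suppose that all elements of $S$ have height $t$ and that $\alpha(S)<n$. Then every cell $C$ of depth at most $J_0$ satisfies
\[
\mu_C(S)\le4n\,\mu_C(Y_{t+1})+\eta.
\]
\end{lem}

\begin{proof}
Let $e_j\in[0,1]$ be the least nonnegative upper bound for $\mu_C(S)-4n\mu_C(Y_{t+1})$ over cells $C$ of depth at most $j$. Suppose $j<M^5$, let $C$ be a translate of a Bohr set $B$ of depth at most $j$, and take $B'\prec B$ of depth at most $j+1$. Put
\[
s(u)=\mu_{u+B'}(S),\qquad y(u)=\mu_{u+B'}(Y_{t+1})+\eta^3.
\]
Fix $z\in G$ and consider the graph induced on $S\cap(z+2\cdot B')$. A vertex $z+2b$ has degree at most $|Y_{t+1}\cap(z+b+B')|\le|B'|\,y(z+b)-1$. The Caro--Wei inequality gives
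\[
\E_{b\in B'}\frac{1_S(z+2b)}{y(z+b)}\le n.
\]
Average this over $z\in C$ and substitute $u=z+b$. The fraction is at most $\eta^{-3}$, so (B2) yields $\E_{u\in C}\,s(u)/y(u)\le n+1\le2n$.

By Markov's inequality, $s(u)-4ny(u)$ is positive for at most half of the elements $u\in C$. It never exceeds $e_{j+1}$. Using (B2) again,
\[
\mu_C(S)-4n\mu_C(Y_{t+1})\le\E_{u\in C}[s(u)-4ny(u)]+9n\eta^3\le\tfrac12e_{j+1}+9n\eta^3.
\]
Thus $e_j\le e_{j+1}/2+9n\eta^3$. Applying this $2M$ times gives $e_{J_0}\le4^{-M}+18n\eta^3\le\eta$.
\end{proof}

The statement that we carry through the induction says that a set of small independence number cannot contain almost all of $Y_t$ inside a cell.

\begin{defn}
For $0\le k\le\ell$, let $P_k$ be the statement that
\[
\mu_C(Y_t)\le L_k\big(\mu_C(Y_t\setminus S)+\eta\big)
\]
for every $t\in\Z$, every $S\subseteq G$ with $\alpha(S)<M^k$, and every cell $C$ of depth at most $J_k$.
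\end{defn}

A \emph{refinement} of a cell $C$ is a random cell $C'$ such that $|\E\mu_{C'}(X)-\mu_C(X)|\le2\eta^3$ for every $X\subseteq G$. The next lemma contains the dichotomy between sparse and dense cuts. The potential is the square root of the density of $Y_t$.

\begin{lem}\label{lem:cuts}
Let $0\le k<\ell$, assume $P_k$, and put $K=n^7L_k$. Let $Y=Y_t$, let $\alpha(S)<M^{k+1}$, and let $R\supseteq Y\setminus S$. Suppose that $C$ is a cell of depth at most $j\le J_k-5M$ with
\[
K(\mu_C(R)+\eta)\le\mu_C(Y)\le1/K.
\]
Then $C$ has a refinement $C'$ of depth at most $j+5M$ such that
\[
\E\sqrt{\mu_{C'}(Y)}\le0.99\sqrt{\mu_C(Y)}.
\]
\end{lem}

\begin{proof}
Write $L=L_k$ and $\beta=\mu_C(Y)$, and note that $\beta\ge\eta$. It suffices to find a refinement $C'$ of depth at most $j+5M$ and an event $\cE$ with
\begin{equation}\label{eq:event}
\PP[\cE]\le1/19\qquad\text{and}\qquad\E[\mu_{C'}(Y)1_{\cE}]\ge0.3\beta.
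\end{equation}
Indeed, let $\xi=\mu_{C'}(Y)/\beta$. Using $\sqrt\xi\le1+\xi/4$ on $\cE$ and $\sqrt\xi\le(1+\xi)/2$ elsewhere, we get
\[
\E\sqrt\xi\le\frac{1+\E\xi}2+\frac{\PP[\cE]}2-\frac{\E[\xi1_\cE]}4\le1+\eta^2+\frac1{38}-0.075<0.99.
\]

Let $C$ be a translate of $B$, and take $B'\prec B$ of depth at most $j+1$. Put $B_0=2\cdot B'$ and $W=z+B_0$, where $z\in C$ is uniformly random. Since $B_0\subseteq B'+B'$, we have $|\E\mu_W(X)-\mu_C(X)|\le\eta^3$ for all $X$. Let
\[
O_W=\{x\in W\cap Y:\mu_W(2\cdot Y-x)>20\beta\}.
\]

\medskip
\noindent\textbf{Case 1:} $\E\mu_W(O_W)\ge\beta/3$.

Take $C'=u+B'$ with $u\in C$ uniform, and let $\cE$ be the event that $\mu_{C'}(Y)>20\beta$. By (B2), $C'$ is a refinement, and Markov's inequality gives $\PP[\cE]\le1/19$. If $x=z+2b$ with $b\in B'$, then $\mu_W(2\cdot Y-x)=\mu_{z+b+B'}(Y)$. So $\E\mu_W(O_W)$ is the probability, over $z\in C$ and $b\in B'$, that $z+2b\in Y$ and $\mu_{z+b+B'}(Y)>20\beta$. Substituting $u=z+b$ and using (B2), we obtain
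\[
\E[\mu_{C'}(Y)1_\cE]\ge\beta/3-\eta^3\ge0.3\beta.
\]

\medskip
\noindent\textbf{Case 2:} $\E\mu_W(O_W)<\beta/3$.

Fix $W$ for now, and put $\tau=1/(8n^4L)$. We greedily choose cells $C_1,C_2,\dots$, where $C_i$ is a translate of a Bohr set $B_i\prec B_{i-1}$ of depth at most $j+1+4i$. Suppose that $C_1,\dots,C_r$ have been chosen, where $r\ge0$. Take $B_r'\prec B_r$ of depth at most $j+2+4r$. We may assume that $B_r'\prec B_0$, since $B_1\prec B_0$ when $r\ge1$. Define
\[
f_i(x)=\mu_{C_i}(2\cdot Y-x),\qquad U=\{x\in G:f_i(x)\ge\tau\text{ for some }1\le i\le r\},
\]
and let $Z=(W\cap Y\cap S)\setminus(O_W\cup U)$. Stop if $r=M$ or if
\begin{equation}\label{eq:stop}
\mu_W(Z)\le\beta/10+4n^6L(\mu_W(R)+\eta).
\end{equation}
Otherwise, Lemma~\ref{lem:cell} gives $B_{r+1}\subseteq B_r'$ and a translate $C_{r+1}$ of it with
\begin{equation}\label{eq:piece}
\mu_{C_{r+1}}(Z)\ge n^{-3}\qquad\text{and}\qquad\mu_{C_{r+1}}(R)\le\frac1{4n^3L}.
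\end{equation}

Each cell contains a point of the set $Z$ from which it was obtained, and any two points of $C_i$ differ by an element of $B_i+B_i$. Hence (B2) gives
\begin{align}
f_i(x)&\le2\tau&&\text{for all }x\in C_{i'}\text{ with }i'>i,\label{eq:sparse}\\
\mu_W(2\cdot Y-x)&\le21\beta&&\text{for all }x\in C_i.\label{eq:degree}
\end{align}

Suppose that the process reaches $r=M$. By \eqref{eq:sparse}, all the cuts between the cells are sparse. We choose independent sets $I_i\subseteq C_i\cap Y\cap S$ of size $M^k$, in the order $i=M,M-1,\dots,1$. At stage $i$, the union $I$ of the sets already chosen has fewer than $n$ elements. Let
\[
S'=(C_i\cap Y\cap S)\setminus\bigcup_{x\in I}(2\cdot Y-x).
\]
By \eqref{eq:piece} and \eqref{eq:sparse},
\[
L\big(\mu_{C_i}(Y\setminus S')+\eta\big)\le L\Big(\frac1{4n^3L}+2n\tau+\eta\Big)<n^{-3}\le\mu_{C_i}(Y).
\]
So $P_k$ implies that $\alpha(S')\ge M^k$, and we choose $I_i\subseteq S'$. If $x\in I$ and $x'\in I_i$, then $(x+x')/2\notin Y$, so $x$ and $x'$ are distinct and nonadjacent. The union of all the $I_i$ is therefore an independent subset of $S$ of size $M^{k+1}$, a contradiction.

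Thus, for every $W$, the process stops with $r<M$ and with \eqref{eq:stop} satisfied. From now on $r$, $U$ and $Z$ denote their final values, which depend on $W$. Let $C'=u+B_r'$ with $u\in W$ uniform, and let $\cE$ be the event that $C'$ meets $U$. Two applications of (B2) show that $C'$ is a refinement of $C$, and its depth is at most $j+5M$.

If $\cE$ occurs, then (B2) gives $f_i(u)\ge\tau/2$ for some $i\le r$. On the other hand, \eqref{eq:degree} gives
\[
\E_{u\in W}f_i(u)=\E_{x\in C_i}\mu_W(2\cdot Y-x)\le21\beta.
\]
Since $\beta\le1/K$, we conclude that $\PP[\cE]\le42M\beta/\tau\le336M/n^3\le1/19$.

Finally, $W\cap Y\subseteq U\cup O_W\cup R\cup Z$, and $\E\mu_W(R)+\eta\le2\beta/K$. Together with \eqref{eq:stop}, this yields
\[
\E\mu_W(Y\cap U)\ge\beta-\eta^3-\frac\beta3-\frac\beta{10}-5n^6L\cdot\frac{2\beta}K\ge\frac\beta2.
\]
Applying (B2) for each fixed $W$, we get $\E[\mu_{C'}(Y)1_\cE]\ge\E\mu_{C'}(Y\cap U)\ge\beta/2-\eta^3$. This proves \eqref{eq:event}.
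\end{proof}

To pass from $P_k$ to $P_{k+1}$, we cut the heights into at most $M$ blocks and apply $P_k$ to each block. Multiplying the resulting inequalities would lose a factor of about $L_k^M$. Lemma~\ref{lem:cuts} lets us cancel the loss after every block, at the price of some depth.

\begin{lem}\label{lem:key}
The statement $P_k$ holds for all $0\le k\le\ell$.
\end{lem}

\begin{proof}
The statement $P_0$ is trivial, since $\alpha(S)<1$ forces $S=\emptyset$. Assume $P_k$ for some $k<\ell$, and fix $t$ and $S$ with $\alpha(S)<M^{k+1}$. Put
\[
K=n^7L_k,\qquad R=Y_t\setminus S,\qquad\theta(C)=\mu_C(R)+\eta.
\]

Let $t_0=t$. If $\alpha(S\cap Y_{t_i})\ge M^k$, let $t_{i+1}$ be the least integer with $\alpha((S\cap Y_{t_i})\setminus Y_{t_{i+1}})\ge M^k$. Otherwise choose $t_{i+1}>t_i$ with $Y_{t_{i+1}}=\emptyset$, and stop. No edge joins elements of different heights, so the first alternative occurs at most $M-1$ times. We obtain $t_0<\dots<t_r$ with $r\le M$ and $Y_{t_r}=\emptyset$, such that each set $(S\cap Y_{t_i})\setminus Y_{t_{i+1}-1}$ has independence number less than $M^k$.

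Apply $P_k$ to this set, and then apply Lemma~\ref{lem:oneheight} to the elements of $S$ of height $t_{i+1}-1$. For every cell $C$ of depth at most $J_k$, we get
\begin{equation}\label{eq:block}
\begin{aligned}
\mu_C(Y_{t_i})&\le L_k\big(\mu_C(Y_{t_{i+1}-1})+\theta(C)\big)\\
&\le L_k\big((4n+1)\mu_C(Y_{t_{i+1}})+2\theta(C)\big)\le K\big(\mu_C(Y_{t_{i+1}})+\theta(C)\big).
\end{aligned}
\end{equation}

We claim that for $0\le i\le r$, every cell $C$ of depth at most $j_i=J_k-iM^3$ satisfies
\begin{equation}\label{eq:claim}
\mu_C(Y_t)\le K\mu_C(Y_{t_i})+3iK^3\theta(C).
\end{equation}
The case $i=r$ gives $P_{k+1}$, because $j_r\ge J_{k+1}$ and $3MK^3\le n^{23}L_k^3\le L_{k+1}$.

The claim is clear for $i=0$. Suppose it holds for some $i<r$, and write $Y=Y_{t_{i+1}}$. By \eqref{eq:block}, every cell of depth at most $j_i$ satisfies
\begin{equation}\label{eq:weak}
\mu_C(Y_t)\le K^2\mu_C(Y)+(3i+1)K^3\theta(C).
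\end{equation}
We must reduce the coefficient $K^2$ to $K$. Define
\[
\Delta(C)=\mu_C(Y_t)-K\mu_C(Y)-(3i+2)K^3\theta(C).
\]
We show by induction on $s$ that, for $0\le s\le300M$, every cell of depth at most $j_i-5Ms$ satisfies
\begin{equation}\label{eq:potential}
\Delta(C)\le0.99^sK^2\sqrt{\mu_C(Y)}+s\eta^2.
\end{equation}
For $s=0$ this follows from \eqref{eq:weak}. Assume it for some $s<300M$, and let $C$ have depth at most $j_i-5M(s+1)$. If $\mu_C(Y)>1/K$, then $\Delta(C)\le0$ since $\mu_C(Y_t)\le1$. If $\mu_C(Y)<K\theta(C)$, then $\Delta(C)\le0$ by \eqref{eq:weak}. In the remaining case, Lemma~\ref{lem:cuts} gives a refinement $C'$ of depth at most $j_i-5Ms$. By the definition of a refinement,
\[
|\Delta(C)-\E\Delta(C')|\le2\eta^3\big(1+K+(3i+2)K^3\big)\le\eta^2.
\]
Therefore
\[
\Delta(C)\le0.99^sK^2\,\E\sqrt{\mu_{C'}(Y)}+(s+1)\eta^2\le0.99^{s+1}K^2\sqrt{\mu_C(Y)}+(s+1)\eta^2,
\]
which proves \eqref{eq:potential}.

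Now take $s=300M$. Then $0.99^s\le\eta^3$ and $5Ms\le M^3$. So every cell of depth at most $j_{i+1}$ has $\Delta(C)\le\eta\le\theta(C)$, and \eqref{eq:claim} follows for $i+1$.
\end{proof}

Both theorems are deduced from $P_\ell$, applied to the cell $C=G$.

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Take $M=\lfloor(\log|G|)^{1/21}\rfloor$. If $\alpha(G)<n$, then $P_\ell$ with $S=G$ and $t=\min h$ gives $1\le L_\ell\eta$, which is false. Hence $\alpha(G)\ge M^\ell=(\log|G|)^{\Omega(\log\log|G|)}$.
\end{proof}

For Theorem~\ref{thm:main}, write $aX$ for the $a$-fold sumset of $X$, as opposed to the dilate $a\cdot X$. We use the following results on nonempty finite sets of integers, where $Q\ge3$. The first three can be found in~\cite[Chapters 2 and 6]{TV}, and the last is~\cite[Theorem 1.1]{SandersBR}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers.) If $x_1+x_2=x_3+x_4$ has at least $|X|^3/Q$ solutions in $X$, then some $X'\subseteq X$ has $|X'|\ge Q^{-O(1)}|X|$ and $|X'+X'|\le Q^{O(1)}|X'|$.
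\item (Pl\"unnecke--Ruzsa.) If $|X+X|\le Q|X|$, then $|aX-a'X|\le Q^{a+a'}|X|$.
\item (Ruzsa's triangle inequality.) We have $|X-X'||Z|\le|X-Z||Z-X'|$.
\item (Sanders.) If $|X+X|\le Q|X|$, then $2X-2X$ contains a set of the form $\{\sum_{i=1}^da_ig_i:a_i\in\Z,\ |a_i|\le N_i\}$ with $d=O(\log^{O(1)}Q)$ and with size at least $\exp(-O(\log^{O(1)}Q))|X|$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=\lfloor(\log N)^{1/22}\rfloor$ and $m=\lfloor n^{1/3}\rfloor$, so that $m=(\log N)^{\Omega(\log\log N)}$. Let $q$ be the least odd integer exceeding $e^{M^{21}}$, and put $b=\lfloor\log_2q\rfloor\le2M^{21}$. Suppose that a set $A$ of $N$ integers has no sum-avoiding subset of size $m$.

We first find a long progression. At least $N^2/(2m)$ ordered pairs in $A$ have their sum in $A$. By the Cauchy--Schwarz inequality, $x_1+x_2=x_3+x_4$ has at least $N^3/(4m^2)$ solutions in $A$. So some $A'\subseteq A$ satisfies $|A'|\ge m^{-O(1)}N$ and $|A'+A'|\le m^{O(1)}|A'|$. Apply Sanders' theorem to $A'$, discarding any $g_i$ equal to zero. Since $\log m\le\log^2M$ and $\log N\ge M^{22}$, some $N_i$ is at least $q$. Hence there is $g\ne0$ such that
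\[
P=\{0,g,\dots,(q-1)g\}\qquad\text{satisfies}\qquad P-P\subseteq2A'-2A'.
\]
Let $V=3A'-2A'$ and $H=V-V$. Then $H=-H$ and $P\subseteq H$, and the sets $V$, $H$, $2H$ and $3H$ all have size between $m^{-O(1)}N$ and $m^{O(1)}N$.

Next we show that every integer $\lambda\ge2^b$ satisfies
\begin{equation}\label{eq:dilate}
|H\cap\lambda\cdot H|\le m^{O(1)}N/q.
\end{equation}
Let $H_i=H+\lambda\cdot H+\dots+\lambda^i\cdot H$ and $w_i=|H_i+\lambda^i\cdot H|$. Since $P\subseteq H$, uniqueness of expansions in base $\lambda$ gives $w_i\ge2^{bi}$. The triangle inequality with $X=H_i$, $X'=\lambda^{i+1}\cdot(2H)$ and $Z=\lambda^i\cdot H$ gives
\[
w_{i+1}|H|\le w_i\,|H+\lambda\cdot(2H)|.
\]
Letting $i\to\infty$, we find that $|H+\lambda\cdot(2H)|\ge2^b|H|\ge q|H|/2$. A second application, with $X=H$, $X'=\lambda\cdot(2H)$ and $Z=H\cap\lambda\cdot H$, gives
\[
|H+\lambda\cdot(2H)|\,|H\cap\lambda\cdot H|\le|2H||3H|.
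\]
These two bounds prove \eqref{eq:dilate}.

For $t\ge0$, let $V_t=\{x\in V:2^tx\in A\}$. We claim that
\begin{equation}\label{eq:T}
|V_T|<\eta N\qquad\text{for some }T\in\{b,2b,\dots,mb\}.
\end{equation}
If not, choose $x_t\in V_t$ independently and uniformly for each $t\in\{b,2b,\dots,mb\}$. Let $s<t$ be two of these indices. For any integer $a$ and either choice of sign, the equation $2^sx\pm2^ty=a$ has at most $|H\cap2^{t-s}\cdot H|$ solutions in $V^2$. Indeed, $x$ determines $y$, and the values of $x$ in two solutions differ by an element of this intersection. By \eqref{eq:dilate},
\[
\PP\big[2^sx_s+2^tx_t\in A\ \text{ or }\ 2^sx_s=2^tx_t\big]\le\frac{m^{O(1)}}{\eta^2q}<\frac1{m^2}.
\]
So with positive probability the numbers $2^tx_t$ form a sum-avoiding subset of $A$ of size $m$. This contradiction proves \eqref{eq:T}.

Fix such a $T$, and let $u\in A'-P$, so that $u+P\subseteq V$. Identify $G=\Z/q\Z$ with $\{0,\dots,q-1\}$. Define $h(x)$ to be the largest $t\in\{0,\dots,T\}$ with $2^t(u+xg)\in A$, or $-1$ if there is no such $t$. Let $S=Y_0\setminus Y_T$.

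Suppose that $x,y\in S$ are distinct and nonadjacent, and have the same height $t$ and the same parity. Their midpoint in $G$ is then their midpoint in $\Z$, and its height is at most $t$. Since $t+1\le T$, this means that
\[
2^t(u+xg)+2^t(u+yg)=2^{t+1}\Big(u+\frac{x+y}2\,g\Big)\notin A.
\]
So an independent subset of $S$ has fewer than $m$ elements of each height and parity. Consequently $\alpha(S)<2Tm\le4M^{21}m^2<n$, and $P_\ell$ gives
\[
|(u+P)\cap A'|\le|Y_0|\le L_\ell(|Y_T|+\eta q)=L_\ell\big(|(u+P)\cap V_T|+\eta q\big).
\]
Sum this over all $u\in A'-P\subseteq V$ and divide by $q$. We obtain
\[
m^{-O(1)}N\le|A'|\le L_\ell\big(|V_T|+\eta|V|\big)\le L_\ell\,\eta\,m^{O(1)}N,
\]
which is false for large $M$. Hence $\phi(N)\ge m$.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:main} also holds for finite sets $A$ of real numbers, and more generally in any torsion-free abelian group. The reason is that the group generated by $A$ has a homomorphism to $\Z$ that is injective on $A\cup(A+A)$.

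A large gap remains between Theorems~\ref{thm:main} and~\ref{thm:ruzsa}. Our argument is limited by the recursion $L_{k+1}=L_k^4$, which arises because the cuts in Lemma~\ref{lem:cuts} must have density below $1/L_k$. As a result we can run only $O(\log\log N)$ stages. We do not know whether Ruzsa's bound has the right shape.

\begin{prob}
Is there a constant $c>0$ such that $\phi(N)\ge\exp((\log N)^c)$ for all large $N$?
\end{prob}

The same difficulty is present in vector spaces, where cells can be replaced by affine subspaces. For $G=\mathbb F_3^d$, Theorem~\ref{thm:height} gives an independent set of size $d^{\Omega(\log d)}$, and this seems the simplest setting in which to look for an improvement.

\begin{prob}
Is there a constant $c>0$ such that, for all large $d$ and every $h:\mathbb F_3^d\to\Z$, the graph $\cG_h$ has an independent set of size at least $\exp(d^c)$?
\end{prob}

\end{document}
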